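# Soliton resolution for periodic waves in the Korteweg–de Vries equation under large finite-energy perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behavior of solutions to the Korteweg–de Vries equation that arise from a smooth periodic or finite-gap wave through an $H^1(\mathbb R)$-perturbation and a phase modulation with square-integrable derivative. We assume no smallness, no decay rate, and no spectral condition. The solution stays bounded. Uniformly over all windows of a fixed length, it resolves into waves from the isospectral torus of the background and isolated solitons, one for each discrete eigenvalue of the Lax operator. In particular, solitons are the only obstruction to the asymptotic stability of cnoidal waves. The proof rests on a principle that we establish for *every* bounded solution: all limits of its space-time translates are reflectionless on the absolutely continuous spectrum of multiplicity two. This extends Remling's theorem from the shift to the Korteweg–de Vries flow.

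## 1. Introduction

A disturbance of a periodic wave in a conservative medium cannot be damped. It can only spread out or condense into coherent structures. Soliton resolution is the expectation that, after a long time, an observer sees nothing but undisturbed waves and solitons riding on them. We prove this for the Korteweg–de Vries (KdV) equation
$$q_t-6qq_x+q_{xxx}=0,\qquad x\in\mathbb R,\ t\ge0, \tag{1.1}$$
which becomes $u_t+uu_x+u_{xxx}=0$ upon setting $u=-6q$.

Bukieda and de Rijk [3] recently proved that cnoidal waves are stable, up to a slowly varying phase, under perturbations that are small in $H^2(\mathbb R)$. They ask whether the solution converges to a modulated wave, and explain that solitons can prevent this. They also leave open the case of data with a non-localized phase. At the linear level, asymptotic stability was shown by Rodrigues [22].

The known nonlinear asymptotics come from inverse scattering. Following work of Kuznetsov and Mikhailov [14], Mikikits-Leitner and Teschl [17] obtained precise expansions for perturbations of finite-gap waves that are integrable against $(1+|x|)^7$, away from certain transition regions. To our knowledge, no asymptotic description was available for perturbations that merely lie in a Sobolev space, even small ones, or for backgrounds with infinitely many gaps. We treat both, for data of any size, by means of a general principle that we state first.

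### 1.1. Principle of reflectionless limits

For a real potential $p\in L^\infty(\mathbb R)$ set $H_p=-\partial_x^2+p$. For $z\notin\mathbb R$, let $y_\pm$ be nontrivial solutions of $H_py=zy$ that are square-integrable at $\pm\infty$. The *Weyl functions* $m_\pm(z;x)=\pm y_\pm'(x)/y_\pm(x)$ are Herglotz functions of $z$, that is, holomorphic self-maps of the upper half-plane $\mathbb C_+$. Values at real points $\lambda$ always mean nontangential limits from $\mathbb C_+$.

**Definition 1.1.** Let $\Sigma(p)$ be the set of $\lambda\in\mathbb R$ at which both $m_\pm(\lambda;0)$ exist and lie in $\mathbb C_+$. We call $p$ *reflectionless* on $S\subset\mathbb R$ if $m_+(\lambda;0)=-\overline{m_-(\lambda;0)}$ for a.e. $\lambda\in S$.

The set $\Sigma(p)$ is an essential support of the absolutely continuous spectrum of multiplicity two. By a *solution* of (1.1) we mean a real function that, on each strip $\mathbb R\times[0,t_0]$, is a uniform limit of bounded smooth solutions with bounded derivatives.

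**Theorem 1.2 (Reflectionless limits).** *Let $q\in L^\infty(\mathbb R\times[0,\infty))$ be a solution of (1.1). Suppose that $|x_n|+t_n\to\infty$ and that $q(x_n+\cdot,t_n)\to p$ weak-$*$ in $L^\infty(\mathbb R)$. Then $p$ is reflectionless on $\Sigma(q(0))$.*

Nothing is assumed about the behavior of $q$ at spatial infinity or about the structure of $\Sigma(q(0))$. For $t_n=0$ the statement follows from Remling's theorem [19, 20], which builds on work of Breimesser and Pearson [2]. Kotani [13] obtained a version for the KdV flow with special initial data. Remling [21] raised the general question for flows of Toda type, and Theorem 1.2 answers its KdV form.

### 1.2. Main result

Let $w$ be a nonconstant smooth solution of (1.1) that is either periodic in $x$ or a quasi-periodic finite-gap solution. Put $w_0=w(0)$ and $\mathsf E=\sigma(H_{w_0})$. Among the bounded continuous potentials that are reflectionless on $\mathsf E$, let

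- $\mathcal T$ be the set of those with spectrum $\mathsf E$;
- $\mathcal S_E$ be the set of those with spectrum $\mathsf E\cup\{E\}$, where $E\in\mathbb R\setminus\mathsf E$.

Elements of $\mathcal T$ are determined by their Dirichlet data [23], so $\mathcal T$ is the classical isospectral torus of $w_0$, see [7, 16]. For a cnoidal wave it consists of the translates of $w_0$. Elements of $\mathcal S_E$ are the one-soliton profiles
$$p=\tilde w-2\partial_x^2\log\Big(1+\int_x^\infty y^2\Big),\qquad \tilde w\in\mathcal T,\quad H_{\tilde w}y=Ey, \tag{1.2}$$
where $y\neq0$ is real and decays at $+\infty$; see Lemma B.2.

We consider initial data
$$q_0(x)=w_0(x+\varphi_0(x))+v_0(x),\qquad \mathcal E:=\|\varphi_0'\|_{L^2(\mathbb R)}+\|v_0\|_{H^1(\mathbb R)}<\infty, \tag{1.3}$$
and measure the local distance of the solution to the torus by
$$d_L(x,t)=\inf_{p\in\mathcal T}\|q(t)-p\|_{L^\infty(x-L,x+L)}.$$

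**Theorem 1.3 (Soliton resolution).** *There is a strictly decreasing function $c\colon\mathbb R\setminus\mathsf E\to\mathbb R$, depending only on $\mathsf E$, such that the following holds for all data (1.3).*

*The solution $q$ of (1.1) is global and bounded. The spectrum of $H_{q_0}$ consists of $\mathsf E$ and at most countably many isolated eigenvalues $E_j$. There are curves $X_j(t)=c(E_j)t+o(t)$ with these properties.*

(i) *(Resolution). Let $t_n\to\infty$ and $x_n\in\mathbb R$. Along a subsequence, $q(x_n+\cdot,t_n)$ converges locally uniformly to some $p$. Along any such subsequence, either $x_n-X_j(t_n)$ is bounded for exactly one $j$ and $p\in\mathcal S_{E_j}$, or it is unbounded for every $j$ and $p\in\mathcal T$.*

(ii) *(Convergence away from the solitons). For all $L,\varepsilon>0$ there are a finite set $J$ and $L'>0$ such that $d_L(x,t)\le\varepsilon$ whenever $t\ge L'$ and $|x-X_j(t)|\ge L'$ for all $j\in J$.*

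(iii) *(Stability). For all $L,\varepsilon>0$ there is $\delta>0$, independent of the data, such that $\mathcal E\le\delta$ implies $d_L(x,t)\le\varepsilon$ for all $x\in\mathbb R$ and $t\ge0$.*

The class in which $q$ is unique is specified in §5.1. The phase $\varphi_0$ may be unbounded, and there may be infinitely many solitons. In every uniformly moving frame, apart from countably many, the solution converges locally to $\mathcal T$.

For a cnoidal wave we have $\mathsf E=[e_1,e_2]\cup[e_3,\infty)$. The limits $c_i=\lim_{E\to e_i}c(E)$ are the three characteristic speeds of Whitham's modulation system [5].

**Corollary 1.4 (Asymptotic stability of cnoidal waves).** *Let $w$ be a cnoidal wave and let $q_0$ satisfy (1.3).*

(i) *There is a function $\varphi(x,t)$, smooth in $x$, with*
$$\|q(t)-w_0(\cdot+\varphi(\cdot,t))\|_{L^\infty(\mathbb R)}+\|\varphi_x(t)\|_{L^\infty(\mathbb R)}\to0\qquad(t\to\infty)$$
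*if and only if $H_{q_0}$ has no eigenvalue outside $\mathsf E$.*

(ii) *For each $\varepsilon>0$ there is $\delta>0$ such that, if $\mathcal E\le\delta$ and $L>0$, then $d_L(x,t)\to0$ as $t\to\infty$, uniformly in the region $\min_i|x/t-c_i|\ge\varepsilon$.*

### 1.3. Challenges

For data of the form (1.3), Jost solutions need not exist. Square-integrable potentials can also produce embedded eigenvalues and singular continuous spectrum; see the discussion in [11]. Hence there is no Riemann–Hilbert problem to deform. The variational method of [3] requires smallness and does not detect dispersion.

Remling's theorem is insensitive to singular spectrum, but its proof needs transfer matrices that act as hyperbolic contractions of $\mathbb C_+$. This holds in the spatial direction. It fails along a general ray $x=vt$, because some spectral components travel faster than the observer and others slower.

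### 1.4. Strategy of proof

Let $P=(x,t)$ and $N=|x|+t$. Let $\psi_\pm(z;P)$ be the Weyl solutions, transported from the origin to $P$ by the Lax pair. The proof of Theorem 1.2 has two parts.

First, we join the origin to $P$ by two segments, along each of which the transfer matrix or its inverse is a contraction. This writes $N^{-1}\log|\psi_-|$, up to a small error, as a difference of two positive harmonic functions. We show that their slopes at height $K/N$ above $\Sigma(q(0))$, with $K$ large, agree with their slopes at macroscopic heights. By the Luzin–Privalov theorem, the two slopes cancel only on a null set. Hence $|\psi_+/\psi_-|$ is very large or very small at height $K/N$.

Second, we magnify the spectral parameter by the factor $N$. The transfer matrices then converge to entire functions of exponential type. A maximum principle shows that the diagonal Green's function is almost purely imaginary wherever $|\psi_+/\psi_-|$ is very large or very small. This is the reflectionless property.

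For Theorem 1.3 we use a local sum rule to show that the reflection coefficient of $q_0$ is integrable at high energies. Its modulus is conserved, so a trace formula yields compactness of the orbit. Theorem 1.2 then identifies the limits, and a nodal-domain argument shows that distinct solitons have distinct speeds.

### 1.5. Outline of paper

Section 2 introduces the transfer matrices, and §3 proves Theorem 1.2. The reflection coefficient is estimated in §4. Theorem 1.3 and Corollary 1.4 are proved in §5, and §6 lists open questions. Appendix A collects the standard facts (W1)–(W4) and (PL) used below. Appendix B concerns the background wave.

## 2. Transfer matrices

We write $V_\pm=(1,\pm m_\pm)^\top$ and
$$G=\frac{-1}{m_++m_-},\qquad \mathbf M=\frac G2\big(V_+V_-^\top+V_-V_+^\top\big).$$
These are the diagonal Green's function and the Weyl matrix. On the real axis we define Krein's function and the reflection coefficient by
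$$\xi=\frac1\pi\arg G\in[0,1],\qquad R=\frac{m_++\overline{m_-}}{m_++m_-}.$$
For a solution $q$, the argument $P=(x,t)$ refers to the potential $q(t)$ at the point $x$. We set $O=(0,0)$ and $|P|=|x|+|t|$.

**Lemma 2.1 (Transfer matrix).** *For each solution $q$ there is a continuous function $T(z;P)\in\mathrm{SL}_2(\mathbb C)$, entire in $z$ and real for real $z$, with $T(z;O)=I$ and the following properties. For $z\notin\mathbb R$ we have $T(z;P)V_\pm(z;O)=\psi_\pm(z;P)V_\pm(z;P)$, where*
$$\psi_+\psi_-=\frac{G(z;P)}{G(z;O)},\qquad \frac{\psi_-}{\psi_+}=\exp\int_O^P\frac{dx+(4z+2q)\,dt}{G}, \tag{2.1}$$
*and the integral is independent of the path. Along any segment,*
$$d\big(T(z')^{-1}T(z)\big)=(z-z')\,T(z')^{-1}\begin{pmatrix}0&4\,dt\\(2q-4z-4z')\,dt-dx&0\end{pmatrix}T(z). \tag{2.2}$$
*If $q$ is bounded, then, uniformly for $z$ in bounded sets,*
$$\|T(z;P)T(z;P')^{-1}\|\le e^{C(1+|P-P'|)}. \tag{2.3}$$

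*Proof.* For smooth $q$, equation (1.1) is the compatibility condition of
$$T_x=\begin{pmatrix}0&1\\q-z&0\end{pmatrix}T,\qquad T_t=\begin{pmatrix}-q_x&4z+2q\\(4z+2q)(q-z)-q_{xx}&q_x\end{pmatrix}T.$$
This defines $T$ and gives (2.2). The second equation has bounded coefficients, so it preserves square-integrability at $\pm\infty$. Thus $T$ transports the Weyl solutions. The identities (2.1) follow from $\det T=1$ and
$$d\log\psi_\pm=\pm m_\pm\big(dx+(4z+2q)\,dt\big)-q_x\,dt.$$

For $z=i$, the bound (2.3) follows from (2.1) and (W1). For other $z$, apply Gronwall's inequality to (2.2) with $z'=i$ on unit segments, and multiply the results. The constants depend on $q$ only through its supremum.

For a uniform limit of smooth solutions on a strip, (2.1) and (W1) give convergence of $T$ for $z\notin\mathbb R$. By (2.3) and Vitali's theorem, $T$ converges for all $z$, and all assertions pass to the limit. ∎

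The lemma implies
$$\mathbf M(z;P)=T(z;P)\,\mathbf M(z;O)\,T(z;P)^\top, \tag{2.4}$$
so $\sigma(H_{q(t)})$ is independent of $t$ by (W2). Moreover, $|R|=|\det(V_+,\overline{V_-})/\det(V_+,V_-)|\le1$ is independent of $P$ almost everywhere, as observed in [21]. Since $|\cos\pi\xi|=|\operatorname{Re}(m_++m_-)|/|m_++m_-|\le|R|$, we obtain
$$|1-2\xi(\lambda;P)|\le|R(\lambda;O)|\quad\text{for a.e. }\lambda. \tag{2.5}$$

Throughout, $k=\sqrt z$ with $\operatorname{Im}k\ge0$.

**Lemma 2.2 (Growth exponents).** *Let $q$ be a bounded solution and let $N_n=|P_n|\to\infty$. Along a subsequence, $P_n/N_n\to(a,b)$ and $N_n^{-1}\log|\psi_\pm(\cdot;P_n)|\to\mp g$ locally uniformly on $\mathbb C\setminus\mathbb R$. The function $g$ is harmonic, satisfies $g(\bar z)=g(z)$ and $|g(z)|\le C(1+|z|)^3/|\operatorname{Im}z|$, and obeys*
$$g(z)=a\operatorname{Im}k+4b\operatorname{Im}k^3+O(1) \tag{2.6}$$
*as $z\to\infty$ in each sector $\delta\le\arg z\le2\pi-\delta$. In particular, $g$ is not constant on $\mathbb C_+$.*

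*Proof.* By (W1) and the Herglotz representation, $|1/G|\le C(1+|z|^2)/|\operatorname{Im}z|$. Together with (2.1), this gives all claims but (2.6).

Put $\rho_k(x)=-ike^{2ik|x|}$. In the given sectors, the resolvent expansion yields
$$\frac1{2G}=-ik+\frac{i}{2k}\rho_k*q+O(|k|^{-3}),\qquad \frac{4z+2q}{2G}=-4ik^3+2ik(\rho_k*q-q)+O(|k|^{-1}).$$
In (2.1), use the path $O\to(x,0)\to(x,t_n)\to P_n$ and average over $x$ against a test function $\chi$ of integral one. Since $\|\rho_k*\chi-\chi\|_{L^1}\le C/|k|$, dividing by $N_n$ and letting $n\to\infty$ gives (2.6). ∎

## 3. Reflectionless limits

In this section $q$ is a bounded solution, and $P_n=(x_n,t_n)$ is a sequence along which the conclusions of Lemma 2.2 hold. We set
$$Q_n(z)=\psi_+(z;P_n)/\psi_-(z;P_n).$$
We fix a compact set $S\subset\Sigma(q(0))$ on which $m_\pm(\lambda;O)$ stay in a compact subset of $\mathbb C_+$. We also fix a disc $B=\{|z|<\Lambda\}$ containing $S$, and put $B_+=B\cap\mathbb C_+$.

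We write $z=\lambda+i\eta$ and denote the Poisson integral at height $\eta$ by $\mathcal P_\eta$. Functions $f_n$ are *bounded in measure* on $S$ if $\limsup_n|\{\lambda\in S:|f_n(\lambda)|>A\}|\to0$ as $A\to\infty$. Finally, $\Delta(z;P)$ is the sum of the hyperbolic distances from $m_+(z;P)$ and $m_-(z;P)$ to $i$.

### 3.1. Growth near the real axis

The first bound below is a space-time version of an estimate of Last and Simon [15].

**Lemma 3.1 (Bounds on the spectrum).** *We have $\sup_P\int_S\|T(\lambda;P)\|^2d\lambda<\infty$. For any points $P_n'$ and any positive $\eta_n\to0$, the functions $\Delta(\lambda+i\eta_n;P_n')$ are bounded in measure on $S$.*

*Proof.* A direct computation gives $\det\operatorname{Im}\mathbf M=|G|^2\operatorname{Im}m_+\operatorname{Im}m_-$. Hence $\operatorname{Im}\mathbf M(\lambda;O)$ is uniformly positive definite on $S$, and (2.4) yields
$$\|T(\lambda;P)\|^2\le C\operatorname{Im}\operatorname{tr}\mathbf M(\lambda;P).$$
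The trace is a Herglotz function whose value at $i$ is bounded by (W1). This proves the first claim.

Let $F$ be one of the Herglotz functions $m_\pm(\cdot;P)$ and $-1/m_\pm(\cdot;P)$. Real unimodular matrices preserve the form $\operatorname{Im}(\bar yy')$ on vectors $(y,y')^\top$, so $\operatorname{Im}F\ge C^{-1}\|T\|^{-2}$ on $S$. By the Cauchy–Schwarz inequality,
$$C\operatorname{Im}F(\cdot+i\eta)\ge\mathcal P_\eta(\mathbf 1_S\|T\|^{-2})\ge\frac{(\mathcal P_\eta\mathbf 1_S)^2}{\mathcal P_\eta(\mathbf 1_S\|T\|^2)}.$$
As $\eta\to0$, the numerator tends to $1$ a.e. on $S$, while the denominator is bounded in $L^1$ uniformly in $P$. Lower bounds on $\operatorname{Im}m$ and $\operatorname{Im}(-1/m)$ confine $m$ to a compact subset of $\mathbb C_+$, which gives the second claim. ∎

Set $c_*=8\Lambda+2\|q\|_\infty$, and write $F^\#(z)=\overline{F(\bar z)}$.

**Lemma 3.2 (Monotone segments).** *Let $P'-P=(x,t)$ with $t\ge0$ and $x\ge c_*t$. There is an entire function $F$ such that, on $\overline{B_+}$,*
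$$\max\{1,|F^\#|\}\le|F|\le\|T(P')T(P)^{-1}\|,$$
*and, on $B_+$,*
$$\Big|\log\Big|\frac{\psi_-(P')}{\psi_-(P)}\Big|-\log|F|\Big|\le C\big(1+\Delta(P)+\Delta(P')\big). \tag{3.1}$$

*Proof.* Let $(y,y')^\top$ be transported by $T(z)$. Identity (2.2) with $z'=\bar z$ gives
$$d\operatorname{Im}(\bar yy')=-\eta\Big(|y|^2\big(dx+(8\lambda-2q)\,dt\big)+4|y'|^2dt\Big).$$
For $z\in\overline{B_+}$ this is nonpositive along the segment from $P$ to $P'$. In the coordinates $Z_\pm=(y\pm iy')/2$ we have $-\operatorname{Im}(\bar yy')=|Z_+|^2-|Z_-|^2$. In these coordinates, $T(P')T(P)^{-1}$ has the form
$$\begin{pmatrix}F&\tilde F\\\tilde F^\#&F^\#\end{pmatrix},$$
and it does not decrease $|Z_+|^2-|Z_-|^2$.

Applied to $(1,s)^\top$ with $|s|<1$, this gives $|F+\tilde Fs|^2\ge1-|s|^2$. Optimizing in $s$ yields $|F|^2\ge1+|\tilde F|^2$. Applied to $(0,1)^\top$, it gives $|F^\#|^2\le1+|\tilde F|^2$. This proves the first assertion.

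Finally, with $s=(1+im_-(P))/(1-im_-(P))$, which lies in the unit disc,
$$\psi_-(P')\big(1-im_-(P')\big)=(F+\tilde Fs)\,\psi_-(P)\big(1-im_-(P)\big).$$
Since $(1-|s|)|F|\le|F+\tilde Fs|\le2|F|$, we obtain (3.1). ∎

The next lemma carries information from fixed heights down to heights that tend to zero.

**Lemma 3.3 (Convergence of slopes).** *Let $h_n$ be continuous subharmonic functions on $B$ with $0\le h_n\le C$ and $h_n(\bar z)=h_n(z)$. Suppose that they are harmonic in $B_+$ and converge there locally uniformly to $h$. Let $\eta_n\to0$ be positive, and assume that $h_n/\eta_n\to0$ in measure on $S$.*

*Then, for a.e. $\lambda\in S$, the limit $\tau(\lambda)=\lim_{\eta\downarrow0}h(\lambda+i\eta)/\eta$ is finite and equals the nontangential limit of $\partial_\eta h+i\partial_\lambda h$. Moreover,*
$$h_n(\cdot+i\eta_n)/\eta_n\to\tau\quad\text{in measure on }S.$$

*Proof.* Since $\tau$ depends only on $h$, we may pass to subsequences. In particular, we may assume that $h_n/\eta_n\to0$ a.e. on $S$.

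In $B_+$, write $h_n$ as the Poisson integral of $\mathbf 1_{(-\Lambda,\Lambda)}h_n$ plus a remainder $r_n$. By reflection, the $r_n$ extend to uniformly bounded harmonic functions on $B$ that are odd in $\eta$. The Poisson kernel divided by $\eta$ decreases in $\eta$. Hence, for $\lambda\in S$ and small $\eta$, the function
$$\eta\mapsto h_n(\lambda+i\eta)/\eta-C\eta$$
is nonincreasing, and the same holds for $h$. Thus $\tau$ exists in $[0,\infty]$, and
$$\liminf_n\sigma_n\ge\tau\ \text{ a.e. on }S,\qquad\text{where }\sigma_n(\lambda)=\frac{h_n(\lambda+i\eta_n)-h_n(\lambda)}{\eta_n}. \tag{3.2}$$

In the limit, $h=\mathcal P_\eta h_0+r$, with $h_0\ge0$ bounded and compactly supported and $r$ harmonic and odd. If $\tau(\lambda)<\infty$, then $\int h_0(s)(s-\lambda)^{-2}ds<\infty$. By dominated convergence,
$$\partial_\eta h+i\partial_\lambda h=\frac1\pi\int\frac{h_0(s)\,ds}{(s-z)^2}+\partial_\eta r+i\partial_\lambda r$$
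then has the nontangential limit $\tau(\lambda)$.

For an upper bound, we use the Riesz decomposition on a slightly smaller disc containing $S$:
$$h_n(z)=\int\log|z-s|\,d\nu_n(s)+\tilde r_n(z).$$
The $\nu_n$ are positive measures on the real axis with bounded mass. The $\tilde r_n$ are harmonic, even in $\eta$, and locally uniformly bounded. We may assume that $\nu_n\to\nu$ weakly and that $\tilde r_n$ converges. Then $\partial_\eta h=\pi\mathcal P_\eta\nu+O(\eta)$ tends a.e. to $\pi\nu'$, where $\nu'$ is the density of $\nu$. As $h\ge0$, this gives $\tau\ge\pi\nu'$ a.e. on $S$.

On the other hand,
$$\sigma_n=\frac\pi{\eta_n}\int_0^{\eta_n}\mathcal P_\eta\nu_n\,d\eta+O(\eta_n).$$
So $\sigma_n\ge-C\eta_n$. For each compact $S'\subset S$ that carries no singular mass of $\nu$, we also get
$$\limsup_n\int_{S'}\sigma_n\le\pi\nu(S')=\pi\int_{S'}\nu'.$$
Combined with (3.2) and Fatou's lemma, this forces $\tau=\pi\nu'$ a.e. on $S'$. Dominated convergence gives $\int_{S'}(\tau-\sigma_n)_+\to0$, and therefore $\sigma_n\to\tau$ in $L^1(S')$. Such sets $S'$ exhaust $S$ up to a null set. ∎

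**Proposition 3.4 (Separation of the Weyl solutions).** *For a.e. $\lambda\in S$ we have $g(\lambda+i\eta)\to0$ as $\eta\downarrow0$. After passing to a subsequence, the following holds: whenever $K_n\to\infty$ and $\eta_n=K_n/N_n\to0$,*
$$\big|\log|Q_n(\cdot+i\eta_n)|\big|\to\infty\quad\text{in measure on }S.$$

*Proof.* Let $P_n'=(|x_n|+c_*t_n,\,t_n)$. Lemma 3.2 applies to the segments from $O$ to $P_n'$ and from $P_n$ to $P_n'$. Call the resulting functions $F_n^1$ and $F_n^2$, and set
$$h_n^j=N_n^{-1}\log\max\{|F_n^j|,|(F_n^j)^\#|\},\qquad j=1,2.$$
These functions are nonnegative, symmetric, subharmonic on $B$, and harmonic on $B_+$. They are uniformly bounded by (2.3). Pass to a subsequence with $h_n^j\to h^j$ in $B_+$. By (3.1) and (W1), $g=h^1-h^2$ there.

By Lemma 3.1, $N_nh_n^j$ is bounded in $L^1(S)$. Hence $h_n^j/\eta_n\to0$ in $L^1(S)$, and Lemma 3.3 provides finite slopes $\tau^1,\tau^2$. This proves the first claim.

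The holomorphic function $\partial_\eta g+i\partial_\lambda g$ is not identically zero by Lemma 2.2, and it has the nontangential limit $\tau^1-\tau^2$ a.e. on $S$. The Luzin–Privalov uniqueness theorem shows that $\tau^1\ne\tau^2$ a.e. on $S$.

By (2.1), (3.1) and Lemma 3.1, the functions $\log|Q_n|+2N_n(h_n^1-h_n^2)$, evaluated at $\lambda+i\eta_n$, are bounded in measure on $S$. Thus $K_n^{-1}\log|Q_n(\cdot+i\eta_n)|\to-2(\tau^1-\tau^2)$ in measure. ∎

### 3.2. The microscopic scale

We now relate $Q_n$ to the Green's function. The compactness argument at scale $1/N_n$ follows Avila, Last and Simon [1].

**Proposition 3.5 (Microscopic inequality).** *There is $C>0$ such that, for each fixed $K>0$ and with $z_n=\lambda+iK/N_n$,*
$$\Big(\big|\arg G(z_n;P_n)-\tfrac\pi2\big|-C\min\{|Q_n(z_n)|,|Q_n(z_n)|^{-1}\}\Big)_+\to0 \tag{3.3}$$
*in measure on $S$.*

*Proof.* By Lemma 3.1, the functions
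$$A_n(\lambda)=\|T(\lambda;P_n)\|+\int_0^1\|T(\lambda;sP_n)\|^2ds$$
are bounded in $L^1(S)$. Gronwall's inequality, applied to (2.2) with $z'=\lambda$, gives
$$\|T(\lambda+\zeta/N_n;P_n)\|\le A_ne^{C'A_n|\zeta|},\qquad|\zeta|\le N_n. \tag{3.4}$$

Suppose that (3.3) fails. Then there are $\varepsilon,A>0$ and, for infinitely many $n$, subsets of $S$ of measure at least $\varepsilon$ on which $A_n\le A$ and the expression in (3.3) exceeds $\varepsilon$. Some $\lambda$ lies in infinitely many of these sets. Fix this $\lambda$ and the corresponding subsequence, and abbreviate $m_\pm=m_\pm(\lambda;O)$.

By (3.4), we may assume that $T(\lambda+\zeta/N_n;P_n)$ converges locally uniformly to a unimodular matrix of real entire functions of exponential type. Let $(u_1,u_2)$ be its first row. Locally uniformly for $\zeta\in\mathbb C_+$,
$$\psi_\pm(\lambda+\zeta/N_n;P_n)\to\Psi_\pm:=u_1\pm m_\pm u_2,\qquad G(\lambda+\zeta/N_n;P_n)\to\Gamma:=\frac{-\Psi_+\Psi_-}{m_++m_-}.$$
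On $\mathbb R$, the quantities $|\Psi_+|^2$, $|\Psi_-|^2$ and $\operatorname{Im}\Gamma$ are all comparable to $u_1^2+u_2^2>0$, with constants depending only on $S$. For $\operatorname{Im}\Gamma$ this follows from (2.4).

By Hurwitz's theorem, $\Psi_\pm$ have no zeros in $\mathbb C_+$. Since $\Gamma$ is a Herglotz function, $\int_{\mathbb R}|\Psi_\pm|^2(1+s^2)^{-1}ds<\infty$. For a function of exponential type with these two properties, the logarithm of the modulus equals the Poisson integral of its boundary values plus a real multiple of $\operatorname{Im}\zeta$; see [12, Ch. III]. Thus $Q=\Psi_+/\Psi_-$ satisfies $|Q|\le C_1$ or $|1/Q|\le C_1$ throughout $\mathbb C_+$, with $C_1$ depending only on $S$.

Exchanging $m_+$ with $m_-$ and $u_2$ with $-u_2$ if necessary, we assume that $|Q|\le C_1$. Consider the bounded holomorphic function
$$\Theta=2i\operatorname{Im}m_++(\overline{m_+}+m_-)\,Q.$$
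On $\mathbb R$ one computes $\Theta=(m_++m_-)\overline{\Psi_+}/\Psi_-=-|\Psi_+|^2/\Gamma$. Hence $\operatorname{Im}\Theta>0$ on $\mathbb R$, and so also in $\mathbb C_+$. The bounded harmonic function $\arg\Theta+\arg\Gamma$ equals $\pi$ on $\mathbb R$, and hence everywhere. It follows that
$$\big|\arg\Gamma-\tfrac\pi2\big|=\big|\arg\Theta-\tfrac\pi2\big|\le C_2|Q|\le C\min\{|Q|,|Q|^{-1}\},$$
with $C$ depending only on $S$. At $\zeta=iK$ this contradicts the choice of $\lambda$. ∎

*Proof of Theorem 1.2.* Fix $x\in\mathbb R$ and apply the above to a subsequence of $P_n=(x_n+x,t_n)$. By a diagonal argument, (3.3) remains true with $K$ replaced by a sequence $K_n\to\infty$ such that $\eta_n=K_n/N_n\to0$. Proposition 3.4 then gives
$$\mathcal P_{\eta_n}\xi(\cdot;P_n)=\tfrac1\pi\arg G(\cdot+i\eta_n;P_n)\to\tfrac12\quad\text{in measure on }S.$$
Since $\mathcal P_{\eta_n}\mathbf 1_S\to\mathbf 1_S$ in $L^1(\mathbb R)$, we get $\int_S(\xi(\lambda;P_n)-\frac12)\,d\lambda\to0$.

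By (W1), Krein's function $\xi_p$ of $p$ satisfies $\int_S(\xi_p(\lambda;x)-\frac12)\,d\lambda=0$. Every measurable subset of $\Sigma(q(0))$ is exhausted, up to a null set, by admissible sets $S$. Hence $\xi_p(\cdot;x)=\frac12$ a.e. on $\Sigma(q(0))$, and (W3) completes the proof. ∎

## 4. Estimates on the reflection coefficient

We now study $H_{q_0}$ for data of the form (1.3). Square-integrable perturbations preserve the absolutely continuous spectrum of free and periodic operators, by Deift and Killip [4] and Killip [10]. We adapt Killip's use of harmonic measure so that it covers phase modulations and gives summable bounds over all bands.

Let $\varrho(m,\mu)=|m-\mu|/|m-\bar\mu|$ be the pseudohyperbolic metric on $\mathbb C_+$, so that $|R|=\varrho(m_+,-\overline{m_-})$.

### 4.1. A local sum rule

Let $D\subset\mathbb C_+$ be a half-disc with diameter $I$ in a variable $\zeta$. Here either $z=\zeta$, or $z=\zeta^2$ and $I\subset(0,\infty)$. In this section $\eta=\operatorname{Im}\zeta$. Let $\omega$ be the harmonic measure of $D$ at the midpoint $\zeta_*$ of its vertical radius. Its density is comparable to the distance from the two corners.

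Let $\mu_\pm(x;\zeta)$ be approximate solutions of the Riccati equation on $x\ge0$, with $\mu_-=\overline{\mu_+}$ on $I$. We assume that they belong to $H^1_{\rm loc}$ in $x$ and depend holomorphically on $\zeta$ near $\overline D$. Define $\varkappa$ and $r_\pm$ by
$$2i\varkappa=\mu_+-\mu_-,\qquad2\varkappa r_\pm=q_0-z-\mu_\pm'-\mu_\pm^2.$$
Assume that, for $\zeta\in\overline D$ and $0\le x\le x'$,
$$\pm\operatorname{Im}\mu_\pm\ge\frac{|\varkappa|}A>0,\qquad\int_x^{x'}\operatorname{Im}\varkappa\ge\frac{\eta(x'-x)}A-A,\qquad\|r_\pm\|_{L^2(0,\infty)}\le\epsilon. \tag{4.1}$$

Let $m_L$ solve $m'+m^2=q_0-z$ on $[0,L]$ with $m_L(L)=\mu_+(L)$. This solution stays in $\mathbb C_+$. The function $s_L=(m_L-\mu_+)/(m_L-\mu_-)$ satisfies $|1-s_L|\le2A$ and
$$s_L'=-2i\varkappa s_L-i(1-s_L)(r_+-r_-s_L),\qquad s_L(L)=0. \tag{4.2}$$
Duhamel's formula, (4.1) and Young's inequality give
$$\|s_L\|_{L^2(0,L)}\le C\epsilon/\eta,\qquad\|s_L\|_{L^\infty(0,L)}\le C\epsilon/\sqrt\eta. \tag{4.3}$$

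**Lemma 4.1 (Local sum rule).** *Set $\varsigma(\zeta)=\limsup_{L\to\infty}\|s_L\|_{L^2(0,L)}$. Then, at $x=0$,*
$$\int_I\log\frac1{1-\varrho(m_+,\mu_+)^2}\,d\omega\le2\epsilon\Big(\varsigma(\zeta_*)+\int_{\partial D\setminus I}\varsigma\,d\omega\Big)\le C\epsilon^2,$$
*where $C$ depends only on $A$ and $|I|$.*

*Proof.* On $I$, the function $\varkappa$ is real and $r_-=\overline{r_+}$. So (4.2) gives $(\log(1-|s_L|^2))'=2\operatorname{Im}(r_-s_L)$. Thus the function
$$U_L(\zeta)=2\operatorname{Im}\int_0^Lr_-s_L\,dx,$$
which is harmonic in $D$ and continuous on $\overline D$, equals $-\log(1-|s_L(0)|^2)$ on $I$. Moreover, $|U_L|\le2\epsilon\|s_L\|_{L^2}$ and
$$\int_IU_L\,d\omega=U_L(\zeta_*)-\int_{\partial D\setminus I}U_L\,d\omega.$$
On the arc, $1/\eta$ is $\omega$-integrable. By (4.3) and Fatou's lemma, $\limsup_L\int_IU_L\,d\omega$ obeys both asserted bounds.

For $\zeta\in D$ we have $m_L(0)\to m_+$, since $q_0$ is in the limit point case. Hence the boundary values of the bounded holomorphic functions $s_L(0)$ converge weak-$*$ to those of $(m_+-\mu_+)/(m_+-\mu_-)$. The function $s\mapsto-\log(1-|s|^2)$ is convex, so the claim follows by weak lower semicontinuity. ∎

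### 4.2. Application to modulated waves

**Proposition 4.2 (Reflection coefficient).** *Fix $M>0$. There is $C>0$ such that all data (1.3) with $\mathcal E\le M$ satisfy:*

(i) *almost every point of $\mathsf E$ belongs to $\Sigma(q_0)$;*

(ii) *$\int_\Lambda^\infty|R|\,d\lambda\le C\Lambda^{-1/10}$ for all $\Lambda\ge1$.*

*Moreover, $\int_{\mathsf E}|R|\,d\lambda\to0$ as $\mathcal E\to0$.*

*Proof.* Let $\mu_\pm^0$ be the functions $\pm m_\pm$ associated with $w_0$. Their properties are listed in Lemma B.1. We estimate $\varrho(m_+,\mu_+)$ for suitable $\mu_\pm$. Applied to $q_0(-x)$ and $-\mu_\mp(-x)$, the same argument bounds $\varrho(m_-,-\mu_-)=\varrho(-\overline{m_-},\mu_+)$. The triangle inequality then bounds $|R|$.

*Bounded energies.* Take $\zeta=z$, let $D$ be the upper half of a disc from Lemma B.1(i), and set $\mu_\pm(x)=\mu_\pm^0(x+\varphi_0(x))$. Then
$$2\varkappa r_\pm=v_0-\varphi_0'\,(\partial_x\mu_\pm^0)(x+\varphi_0),$$
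so we may take $\epsilon=C\mathcal E$.

To verify the second condition in (4.1), let $2i\varkappa^0=\mu_+^0-\mu_-^0$. The imaginary part of the Riccati equation gives
$$4\operatorname{Im}\varkappa^0=\frac\eta{\operatorname{Im}\mu_+^0}+\frac\eta{|\operatorname{Im}\mu_-^0|}+\theta',\qquad\theta=\log\Big|\frac{\operatorname{Im}\mu_+^0}{\operatorname{Im}\mu_-^0}\Big|.$$
Here $\theta$ is bounded, and $\theta'=O(\eta)$ because $\varkappa^0$ is real on $I$. Inserting $1=(1+\varphi_0')-\varphi_0'$, we find
$$\Big|\int_x^{x'}\theta'(s+\varphi_0(s))\,ds\Big|\le C+C\eta\sqrt{x'-x}.$$
Hence (4.1) holds. Lemma 4.1 shows that $\varrho(m_+,\mu_+)<1$ a.e. on $I$ and that $\int_I|R|^2d\omega\le C\mathcal E^2$. This proves (i). It also proves the last assertion once (ii) is known.

*High energies.* Take $\zeta=k$ and $D=D_n$ from Lemma B.1(ii), with $n$ large. Set
$$\mu_\pm=\mu_\pm^0(x+\varphi_0)\mp\frac{iv_0}{2k},\qquad f=v_0'+\varphi_0'\,w_0'(x+\varphi_0)\in L^2(\mathbb R).$$
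Substituting the expansions of Lemma B.1(ii), we obtain
$$\varkappa=k+O(n^{-1}),\qquad\operatorname{Im}\varkappa\ge\frac\eta2,\qquad r_\pm=\pm\frac{if}{4k^2}+O_{L^2}(n^{-3}).$$
So (4.1) holds with $\epsilon=Cn^{-2}$ and with $A$ independent of $n$.

The resulting bound $C\epsilon^2$ just fails to give integrability of $|R|$. We improve it by using orthogonality between different bands. By (4.2) and (4.3),
$$s_L'+2iks_L=\frac f{4k^2}+O_{L^2}\big(n^{-3}\eta^{-1}\big).$$
Define
$$a_n^2=\int_{\mathbb R}\frac{\big|\widehat{\mathbf 1_{(0,\infty)}f}(s)\big|^2}{1+|s+2k_n|^2}\,ds,\qquad\text{so that}\quad\sum_na_n^2\le C.$$
For $k\in D_n$ and $s\in\mathbb R$ we have $|s+2k|\ge C^{-1}\eta(1+|s+2k_n|)$. Duhamel's formula, Plancherel's theorem and (4.3) therefore give
$$\varsigma(k)\le\frac C{n^2\eta}\min\Big\{1,\ a_n+\frac1{n\eta}\Big\}\le\frac C{n^2\eta}\Big(a_n+\frac1{\sqrt{n\eta}}\Big).$$
Add to $a_n$ its analogue for the left half-line. Lemma 4.1 then yields
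$$\int_{I_n}|R(k^2)|^2\,d\omega\le Cn^{-4}\big(a_n+n^{-1/2}\big).$$

Within distance $2n^{-3}$ of $k_n$ and $k_{n+1}$ we use $|R|\le1$. On the rest of $[k_n,k_{n+1}]$ we use the Cauchy–Schwarz inequality. Since $d\lambda=2k\,dk$, this gives
$$\int_{k_n^2}^{k_{n+1}^2}|R|\,d\lambda\le Cn^{-2}+Cn^{-1}(\log n)^{1/2}\big(a_n^{1/2}+n^{-1/4}\big).$$
By Hölder's inequality, the sum over $n\ge n_0$ is at most $Cn_0^{-1/5}$. This proves (ii). ∎

**Lemma 4.3 (Spectrum).** *The essential spectrum of $H_{q_0}$ is $\mathsf E$. Each compact subset of $\mathbb R\setminus\mathsf E$ lies in the resolvent set if $\mathcal E$ is small enough.*

*Proof.* The inclusion $\mathsf E\subset\sigma_{\rm ess}(H_{q_0})$ follows from Proposition 4.2(i). Let $d=\operatorname{dist}(\lambda,\mathsf E)>0$. Choose a partition of unity $\sum\chi_j^2=1$ with $|\chi_j'|+|\chi_j''|\le C/L$, subordinate to intervals $J_j$ of length $L\ge1$ with bounded overlap.

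On $J_j$, the potential $q_0$ differs from a translate of $w_0$ by at most $C\sqrt L\|\varphi_0'\|_{L^2(J_j)}+\|v_0\|_{L^\infty(J_j)}$. If this is at most $d/2$, then $\frac d2\|\chi_jy\|\le\|(H_{q_0}-\lambda)\chi_jy\|$ in $L^2$. When we sum in $\ell^2$, the commutators contribute at most $CL^{-1}(\|y\|+\|(H_{q_0}-\lambda)y\|)$.

Fixing $L$ large, we obtain $\|y\|\le C\|(H_{q_0}-\lambda)y\|$ for all $y\in H^2(\mathbb R)$ supported outside a large interval. Hence $\lambda\notin\sigma_{\rm ess}(H_{q_0})$. If $\mathcal E$ is small, the bound holds for all $y\in H^2(\mathbb R)$, locally uniformly in $\lambda$. ∎

## 5. Long-time analysis

### 5.1. Global bounds

Let $\tilde\varphi$ be a mollification of $\varphi_0$. Then $\tilde\varphi'\in H^\infty(\mathbb R)$ and $\varphi_0-\tilde\varphi\in H^1(\mathbb R)$. Set $W(x,t)=w(x+\tilde\varphi(x),t)$, so that $q_0-W(0)\in H^1(\mathbb R)$. The function $W$ and all its derivatives are bounded, and its residual in (1.1) is bounded in every $H^s(\mathbb R)$, uniformly in time.

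For such $W$, Palacios [18] proved that (1.1) is globally well-posed in $W+C([0,\infty),H^s(\mathbb R))$ for each $s\ge1$. We take $q$ to be the unique solution in this class with $s=1$. Approximating $q_0-W(0)$ by functions in $H^\infty(\mathbb R)$ shows that $q$ is a solution in the sense of §1.1.

**Lemma 5.1 (Compactness).** *Fix $M>0$. The functions $q(x+\cdot,t)$, where $x\in\mathbb R$, $t\ge0$, and $q$ ranges over all solutions with $\mathcal E\le M$, are uniformly bounded. They form a precompact set for locally uniform convergence.*

*Proof.* Let $E_*$ be a common lower bound for the spectra. By (2.5), Proposition 4.2(ii) and (W4),
$$q(P)=E_*+\int_{E_*}^\infty\big(1-2\xi(\lambda;P)\big)\,d\lambda, \tag{5.1}$$
and the tails of this integral are uniformly small. This gives the uniform bound.

Let $p_n$ be functions from the family with $p_n\to p$ weak-$*$, and let $x_n\to x$. By (W1) and (5.1), $p_n(x_n)$ converges to a limit that depends only on $p$ and $x$. This implies locally uniform convergence. ∎

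### 5.2. Soliton velocities

Let $\mathcal H$ be the space of continuous real functions on $\mathbb C$ that grow at most polynomially, vanish on $\mathsf E$, and are harmonic elsewhere. For finite-gap sets, the function $c$ below and its monotonicity appear in [17].

**Lemma 5.2 (Velocity function).** *There are unique $\gamma,\beta\in\mathcal H$ with*
$$\gamma=\operatorname{Im}k+O(1),\qquad\beta=4\operatorname{Im}k^3+O(1)$$
*in each sector $\delta\le\arg z\le2\pi-\delta$. On $\mathbb R\setminus\mathsf E$ we have $\gamma>0$, and $c=-\beta/\gamma$ is strictly decreasing.*

*Let $E\notin\mathsf E$ be an eigenvalue of $H_{q_0}$, and let $\phi(\cdot,t)$ be a real normalized eigenfunction of $H_{q(t)}$ for $E$. Then*
$$\log|\phi(x,t)|\le-\gamma(E)\,|x-c(E)t|+o(|x|+t). \tag{5.2}$$

*Proof.* We first show that every limit $g$ in Lemma 2.2 extends to an element of $\mathcal H$. By (2.3), $g$ is bounded on bounded sets.

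Near a point $E\in\mathbb R\setminus\mathsf E$, the functions $m_\pm(\cdot;O)$ are meromorphic by Lemma 4.3. Let $\tilde V_\pm$ be holomorphic nonvanishing multiples of $V_\pm(\cdot;O)$ there. The functions
$$u_n^\pm=N_n^{-1}\log\|T(\cdot;P_n)\tilde V_\pm\|$$
are subharmonic and uniformly bounded, and they converge to $\mp g$ off the real axis. So both $g$ and $-g$ have nonnegative distributional Laplacian, and $g$ extends harmonically. The sub-mean value inequality also gives
$$\limsup_nu_n^\pm(E)\le\mp g(E). \tag{5.3}$$

By Propositions 3.4 and 4.2(i), $g$ has boundary value zero a.e. on $\mathsf E$. Being locally bounded, it extends continuously by zero to $\mathsf E$; at a band edge $e$ one uses the coordinate $\sqrt{z-e}$. Hence $|g|$ is subharmonic on $\mathbb C$. Nonnegative subharmonic functions satisfy $u(z)^{1/2}\le C\int_{|z'-z|<1}u^{1/2}$, so the bound in Lemma 2.2 gives polynomial growth. Thus $g\in\mathcal H$.

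The sequences $P_n=(n,0)$ and $P_n=(0,n)$ now produce $\gamma$ and $\beta$. Applying (PL) to the modulus of a difference shows that an element of $\mathcal H$ is determined by the asymptotics (2.6). This proves uniqueness, and shows that $g=a\gamma+b\beta$ for every sequence. Applying (PL) to $\max\{-\gamma,0\}$ gives $\gamma\ge0$, and hence $\gamma>0$ off $\mathsf E$.

Let $E$ be an eigenvalue. Taking residues in (2.4) shows that $(\phi,\phi_x)^\top$ is transported by $T(E;\cdot)$, up to sign. At $O$, this vector is proportional to both $\tilde V_+(E)$ and $\tilde V_-(E)$. Thus (5.3) gives
$$\limsup_nN_n^{-1}\log|\phi(P_n)|\le-|a\gamma(E)+b\beta(E)|.$$
Every sequence $|P_n|\to\infty$ has a subsequence to which this applies, which proves (5.2).

It remains to prove monotonicity. For $v\in\mathbb R$ let $u=v\gamma+\beta$, so that $u=\gamma\,(v-c)$ on $\mathbb R\setminus\mathsf E$. Outside thin sectors around the rays $\arg z\in\{0,\frac{2\pi}3,\frac{4\pi}3\}$, the sign of $u$ for large $|z|$ is that of $\sin(\frac32\arg z)$. Every component $\Omega$ of $\{u\ne0\}$ therefore contains the far end of one of the rays $\arg z\in\{\frac\pi3,\pi,\frac{5\pi}3\}$. Indeed, otherwise (PL) would force the subharmonic function $|u|\mathbf 1_\Omega$ to vanish.

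Suppose that $E<E'$ and $c(E)<v<c(E')$, so that $u(E)>0>u(E')$. Then there is a path in $\{u<0\}$ from $E'$ to a real point to the left of $E$. There is also a path in $\{u>0\}$ from $E$ to infinity. Since $u(\bar z)=u(z)$, both paths can be taken in $\overline{\mathbb C_+}$. They must then meet, which is impossible.

So $c$ is nonincreasing. If it equaled $v$ on an interval, then $u$ and its normal derivative would vanish there. This would give $u\equiv0$, contradicting the asymptotics. ∎

### 5.3. Proof of main result

*Proof of Theorem 1.3.* The assertions on boundedness and on the spectrum are Lemmas 5.1 and 4.3. Let $\phi_j(\cdot,t)$ be a real normalized eigenfunction of $H_{q(t)}$ for $E_j$. Define $X_j(t)$ to be a point where $|\phi_j(\cdot,t)|$ is maximal.

The spectrum is conserved and $q$ is bounded. Hence the Combes–Thomas estimate bounds the resolvent kernel by $C_je^{-\kappa_j|x-x'|}$ on a small circle around $E_j$, with $C_j,\kappa_j>0$ independent of $t$. Integrating over the circle gives
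$$\phi_j(x,t)^2\le|\phi_j(x,t)\,\phi_j(X_j(t),t)|\le C_je^{-\kappa_j|x-X_j(t)|}. \tag{5.4}$$
Since $\phi_j$ is normalized, $|\phi_j(X_j(t),t)|$ is bounded away from zero. Now (5.2) yields $X_j(t)=c(E_j)t+o(t)$.

(i) Convergent subsequences exist by Lemma 5.1. Let $p$ be the limit along one of them. By Theorem 1.2 and Proposition 4.2(i), $p$ is reflectionless on $\mathsf E$. In particular, $\mathsf E\subset\sigma(H_p)$.

By (W1), the matrix measures of $\mathbf M(\cdot;x_n,t_n)$ converge vaguely to that of $p$. By (W2), we thus have $\sigma(H_p)\subset\sigma(H_{q_0})$. Moreover, the limit
$$\lim_n\big(\phi_j^2+(\partial_x\phi_j)^2\big)(x_n,t_n)$$
exists, and it is positive exactly when $E_j\in\sigma(H_p)$. By (5.4), the lower bound at $X_j(t)$ and the eigenvalue equation, this happens exactly when $x_n-X_j(t_n)$ is bounded. The speeds $c(E_j)$ are distinct, so it happens for at most one $j$. This proves (i).

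(ii) If the claim failed, there would be $t_n\to\infty$ and $x_n$ with $d_L(x_n,t_n)>\varepsilon$ and $|x_n-X_j(t_n)|\to\infty$ for every $j$. This contradicts (i), since $\mathcal T$ is invariant under translations.

(iii) Consider solutions $q_n$ with $\mathcal E_n\to0$, and arbitrary points $(x_n,t_n)$. By Lemma 5.1, a subsequence of $q_n(x_n+\cdot,t_n)$ converges locally uniformly to some $p$. By (2.5), the last assertion of Proposition 4.2, (W1) and (W3), the limit $p$ is reflectionless on $\mathsf E$. By Lemma 4.3, $\sigma(H_p)\subset\mathsf E$. Thus $p\in\mathcal T$, which proves (iii). ∎

*Proof of Corollary 1.4.* (i) If $\varphi$ exists, then every limit in Theorem 1.3(i) is a translate of $w_0$. This excludes eigenvalues $E_j$, since a limit along $X_j$ would lie in $\mathcal S_{E_j}$.

Conversely, assume that there are no eigenvalues outside $\mathsf E$. Then $\sup_xd_L(x,t)\to0$ for each $L$. Let $\ell$ be the fundamental period of $w_0$. Choose $\chi\in C_c^\infty(\mathbb R)$ with $\sum_n\chi(\cdot+n\ell)=1/\ell$, and set
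$$F(x,t)=\int\chi(s-x)\,q(s,t)\,e^{-2\pi is/\ell}\,ds.$$
If $q(t)$ is replaced by $w_0(\cdot+\theta)$, then $F$ becomes the constant $\hat w_1e^{2\pi i\theta/\ell}$. Here $\hat w_1\ne0$ is the first Fourier coefficient of the cnoidal wave. Hence $|F|\to|\hat w_1|$ and $F_x\to0$ uniformly in $x$. For large $t$, a branch of $\varphi=\frac\ell{2\pi}\arg(F/\hat w_1)$ that is continuous in $x$ has the required properties.

(ii) In the coordinate $\sqrt{z-e_i}$, the functions $\beta$ and $\gamma$ extend harmonically across a line on which they vanish. By Hopf's lemma, $\gamma$ has a nonzero normal derivative there, so $c_i$ is finite. By Lemma 4.3 and the uniform lower bound on the spectrum, each $c(E_j)$ lies within $\varepsilon/2$ of some $c_i$ once $\mathcal E$ is small. Theorem 1.3(ii) now gives the claim. ∎

## 6. Discussion and outlook

### 6.1. Rates and phases

Our arguments give no rate of convergence. They also do not determine which point of $\mathcal T$ is observed at a given place and time. For strongly localized perturbations of finite-gap waves, both are provided by [17] away from the transition regions. Describing the phase for all data (1.3) remains open, and we do not address the bound of order $t^{1/2}$ on its $L^2$-norm conjectured in [3].

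### 6.2. Different end states

Theorem 1.2 concerns spectrum of multiplicity two. The restriction is necessary. For a step-like potential, a band belonging to only one end state is absent from the limits at the other end. A version that selects the relevant bands according to the speed of the observer would give access to dispersive shock waves under finite-energy perturbations.

### 6.3. Other integrable flows

Section 3 uses the equation mainly through the transport of Weyl solutions, the existence of monotone directions, and the nonconstancy of the growth exponent. We expect the method to extend to the Toda lattice and to the defocusing nonlinear Schrödinger equation, whose Lax operators are also self-adjoint. We have not carried this out.

## Appendix A. Facts from Weyl theory and function theory

All potentials below are real and bounded. For (W1) and (W2) see [19, 24].

**(W1)** If $p_n\to p$ weak-$*$ in $L^\infty(\mathbb R)$ and $x_n\to x$, then the Weyl functions of $p_n$ at $x_n$ converge locally uniformly on $\mathbb C_+$ to those of $p$ at $x$. Consequently, Krein's functions converge weak-$*$, and the matrix measures of $\mathbf M$ converge vaguely. If $\|p\|_\infty$ is bounded and $z$ stays in a compact subset of $\mathbb C_+$, then $m_\pm(z;x)$ stay in a compact subset of $\mathbb C_+$.

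**(W2)** The function $\mathbf M(\cdot;x)$ is a matrix Herglotz function, and its measure has support $\sigma(H_p)$. At an isolated eigenvalue with real normalized eigenfunction $\phi$, this measure has the atom $\Phi\Phi^\top$, where $\Phi=(\phi(x),\phi'(x))^\top$.

**(W3)** If, for every $x$, we have $\xi(\cdot;x)=\frac12$ a.e. on $S$, then $p$ is reflectionless on $S$. Indeed, for a.e. $\lambda\in S$, the $C^1$-function $G(\lambda;\cdot)$ is nonzero at $0$ and purely imaginary at rational points, hence everywhere. So at $x=0$ the sum $m_++m_-=-1/G$ is imaginary, while $m_+-m_-=G_x/G$ is real.

**(W4)** (Gesztesy and Simon [8].) If $p$ is continuous and $E_*\le\inf\sigma(H_p)$, then
$$p(x)=E_*+\lim_{\alpha\downarrow0}\int_{E_*}^\infty e^{-\alpha\lambda}\big(1-2\xi(\lambda;x)\big)\,d\lambda.$$

**(PL)** Let $u\ge0$ be subharmonic on $\mathbb C$ with at most polynomial growth. Suppose that, for each $\delta>0$, it is bounded outside the sectors of opening $\delta$ around finitely many fixed rays. Then $u$ is bounded by the Phragmén–Lindelöf principle, and hence constant.

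## Appendix B. Properties of the background

Let $\mu_\pm^0(x;z)=\pm m_\pm(z;x)$ for the potential $w_0$. These functions solve $\mu'+\mu^2=w_0-z$. Let $\ell$ be the period of $w_0$; in the finite-gap case take $\ell=\pi$.

**Lemma B.1 (Weyl functions of the background).**

(i) *Every point of $\mathsf E$ outside a discrete set is the center of a closed disc with the following property. The functions $\mu_\pm^0$ continue holomorphically from $\mathbb C_+$ to a neighborhood of the disc. There they are bounded and satisfy $\pm\operatorname{Im}\mu_\pm^0\ge1/C$, uniformly in $x$, and $\mu_-^0=\overline{\mu_+^0}$ for real $z$.*

(ii) *There are $k_n=n\pi/\ell+O(1/n)$ with the following property for large $n$. Let $D_n$ be the half-disc in the $k$-plane over $I_n=[k_n+n^{-3},k_{n+1}-n^{-3}]$. Then $\mu_\pm^0$ continue holomorphically to a neighborhood of $\overline{D_n}$ and are complex conjugates on $I_n$. Uniformly in $x\in\mathbb R$ and $k\in\overline{D_n}$,*
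$$\mu_\pm^0=\pm ik+O(n^{-1}),\qquad\partial_k\mu_\pm^0=\pm i+O(n^{-1}),\qquad\partial_x\mu_\pm^0=\mp\frac{iw_0'}{2k}+O(n^{-2}).$$

*Proof.* In the finite-gap case we have, by [7],
$$\mu_\pm^0=\frac{\frac12\Pi_x\pm i\prod_j(z-e_j)^{1/2}}{\Pi}.$$
Here the $e_j$ are the band edges, and $\Pi$ is the monic polynomial in $z$ whose zeros are the Dirichlet eigenvalues, one in the closure of each gap. This gives (i). It also shows that $\mu_\pm^0\mp ik$ is holomorphic at $k=\infty$, uniformly in $x$. The Riccati equation then gives (ii).

In the periodic case, $(1,\mu_\pm^0)^\top$ are the eigenvectors of the monodromy matrix over $[x,x+\ell]$. Its eigenvalues are distinct and nonreal on $\mathsf E$ outside a discrete set, which gives (i).

For (ii), choose smooth real periodic functions $b_j$ recursively, with $b_1=w_0$, such that
$$\nu_\pm=\pm ik+\sum_{j=1}^{10}b_j\,(\pm2ik)^{-j}$$
solve the Riccati equation up to $O(|k|^{-10})$. Define $k_n$ by $\int_0^\ell(\nu_+-\nu_-)\,dx=2\pi in$. For $k$ within distance $\frac12n^{-3}$ of $D_n$, the monodromy matrix in the basis $(1,\nu_\pm)^\top$ is
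$$\operatorname{diag}\big(e^{\int_0^\ell\nu_+},e^{\int_0^\ell\nu_-}\big)+O(n^{-10}).$$
Its diagonal entries differ by at least $n^{-3}/C$. Hence its eigenvectors are holomorphic and within $O(n^{-7})$ of the basis vectors, so that $\mu_\pm^0=\nu_\pm+O(n^{-6})$. Cauchy's estimate and the Riccati equation give the bounds on the derivatives. ∎

The last lemma is an instance of the double commutation method [9].

**Lemma B.2 (One-soliton profiles).** *Every $p\in\mathcal S_E$ has the form (1.2).*

*Proof.* Let $\phi$ be a real normalized eigenfunction of $H_p$ for $E$. Set
$$Y(x)=\int_{-\infty}^x\phi^2,\qquad y=\phi/Y,\qquad\tilde w=p-2(\log Y)''.$$
The eigenvalue equation gives $\phi^2+(\phi')^2\le CY$, so $\tilde w$ is bounded and continuous. One checks that $H_{\tilde w}y=Ey$, and that
$$f\mapsto f-y\,\frac{\phi f'-\phi'f}{E-z}$$
maps solutions of $H_pf=zf$ to solutions of $H_{\tilde w}f=zf$.

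On Cauchy data, this map acts by a unimodular matrix that is bounded in $x$, real for real $z$, and holomorphic for $z\ne E$. It therefore maps Weyl solutions to Weyl solutions. As in §2, it preserves $|R|$ and the spectrum away from $E$.

Finally, $\int_x^\infty y^2=1/Y-1$. So $y$ is square-integrable at $+\infty$ but not at $-\infty$, and $E$ is not an eigenvalue of $H_{\tilde w}$. Hence $\tilde w\in\mathcal T$, and (1.2) follows. ∎
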